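\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\pj}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\D}{\mathbf{D}^b_{\mathrm{coh}}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cQ}{\mathscr{Q}}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\sEnd}{\mathscr{E}\!\mathit{nd}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
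\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Td}{td}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title{Crepant walls, flops and Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how a $K$-equivalence can be broken into elementary steps, and
whether the Hochschild structure can be carried along these steps.  There
are three results:
\begin{enumerate}
\item[--] two smooth projective varieties are $K$-equivalent if and only
if they are joined by crepant wall crossings of smooth Artin stacks, and
one explicit family of linear representations provides all the local
models;
\item[--] the Hochschild homology of a categorical resolution of $Z$ that
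is linear over $Z$ is at least as large as the intersection cohomology
of $Z$; and
\item[--] there is a flop $X\dashrightarrow X^+$ of a smooth Calabi-Yau
fivefold such that no linear categorical resolution of $X^+$ has the
derived category, or even the Hochschild homology, of $X$.
\end{enumerate}
The conjecture that birational Calabi-Yau manifolds are derived equivalent
is neither proved nor disproved here.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The Hochschild structure of a smooth projective variety $X$, as defined by
C\u ald\u araru, is made up of the ring $HH^*(X)$, the module $HH_*(X)$,
and the Mukai pairing.  In~\cite{Cal} he conjectured that the
Hochschild-Kostant-Rosenberg isomorphism, twisted by $\Td_X^{1/2}$,
identifies it with the corresponding structure on polyvector fields and
forms.  This is now a theorem~\cite{CVdB,CRVdB,Mar,Ram}.

One application proposed in~\cite{Cal} was to compare an orbifold with a
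crepant resolution, using the derived invariance of the Hochschild
structure.  The natural setting for such comparisons is $K$-equivalence.
Smooth projective varieties $X$ and $X'$ are {\em $K$-equivalent} if there
are birational morphisms $p:W\ra X$ and $q:W\ra X'$ from a smooth
projective variety with $p^*\omega_X\cong q^*\omega_{X'}$.  Birational
Calabi-Yau manifolds are the main example.  Bondal and Orlov~\cite{BO} (for
flops) and Kawamata~\cite{KawDK} conjectured that such varieties are derived
equivalent.

\subsection{}
The usual plan for comparing $X$ with $X'$ is to factor the birational map
into steps that preserve the canonical class~\cite{KawDK,Wang}.  Two kinds
of factorization are known, and each gives up something.  Birational
minimal models are joined by flops~\cite{KawFlops}, which preserve the
canonical class but pass through singular varieties.  Every birational map
is a sequence of wall crossings for a $\Gm$-action on a smooth
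variety~\cite{AKMW,Wlo}, but these change the canonical class.

Our first result is that smoothness and the canonical class can both be
kept, provided that Artin stacks are allowed in between.

\subsection{}
\label{subsec:models}
Fix integers $2\leq c\leq n$ and $r_1,\dots,r_n\geq 1$, and set
$r_0=r_1+\cdots+r_c$.  Let $V=\bigoplus_{j=0}^n\Mat_{r_j}$ be the sum of the
spaces of square matrices of these sizes.  The connected reductive group
\[
G=\Bigl\{(g_j)\in\prod_{j=0}^n\GL_{r_j}\ \Big|\
\begin{array}{ll}
\det g_j=(\det g_0)^{-1} & \text{for } 1\leq j\leq c,\\
\det g_j=1 & \text{for } j>c
\end{array}\Bigr\}
\]
acts on $V$ by left multiplication.  By the choice of $r_0$ it preserves
the volume form.  We call $[V/G]$ a {\em determinantal model}.  Its good
moduli space is $\A^n$, with coordinates $\det u_0\det u_j$ for
$1\leq j\leq c$ and $\det u_j$ for $j>c$.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{thm:factor}.}
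{\em Smooth projective varieties $X$ and $X'$ are $K$-equivalent if and
only if there are smooth stacks
\[ X=\cX_0,\ \cX_1,\ \dots,\ \cX_m=X' \]
such that $\cX_i$ and $\cX_{i+1}$ are the two sides of a crepant wall for
each $i$.  The walls can be chosen so that all good moduli spaces are
smooth, and so that each wall is \'etale locally a determinantal model
wherever its sides differ.}
\vspace{2mm}

Crepant walls are defined in~(\ref{subsec:walls}).  The notion is close to
the crepant transformations of GIT type of Gonz\'alez and
Woodward~\cite{GW}, except that we do not require the two sides to be
Deligne-Mumford.  The proof is short, and combines weak factorization with
an idea of Satriano and Usatine~\cite{SU}, who showed that log terminal
singularities have crepant resolutions by Artin stacks.  The use of stacks
of matrices to absorb a discrepancy is theirs.  What we add is that this can
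be done compatibly on the two sides of a blow-up and on the wall between
them.

\subsection{}
The other way to proceed is to accept the singular varieties in a sequence
of flops, and to attach to each a smooth category that is local over it.
This is the approach suggested in~\cite{BO,KawDK}, and it is modelled on
results in dimension three~\cite{Bri,Chen,VdB} and on the case of orbifolds.
Kuznetsov's categorical resolutions~\cite{KuzLef} make the idea precise.
We express locality by asking that the category be linear over the singular
variety (Definition~\ref{def:res}).  Hochschild homology puts a constraint
on such categories.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{thm:ih}.}
{\em If $\cD$ is a linear resolution of a projective variety $Z$, then}
\[ \dim HH_*(\cD)\geq\dim IH^*(Z,\C). \]

The argument uses the action of relative correspondences on the
decomposition theorem, as in~\cite{CG,CH}.  For related links between
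intersection cohomology and noncommutative resolutions of reductive
quotients see~\cite{Pad}.  Intersection cohomology can grow under a flop,
and this gives the next result.

\vspace{2mm}
\noindent
{\bf Theorem~\ref{thm:flop}.}
{\em There is a flop $X\dashrightarrow X^+$, with $X$ a smooth projective
Calabi-Yau fivefold and $X^+$ projective, locally factorial and terminal,
such that
\[ \dim HH_*(\cD)\geq\dim HH_*(X)+8 \]
for every linear resolution $\cD$ of $X^+$.  In particular, no such $\cD$ is
equivalent to $\D(X)$.}
\vspace{2mm}

Thus one cannot assign a linear resolution to every terminal minimal model
so that smooth models get their derived categories and flops give
equivalences.  Hu and Schimpf~\cite{HS} recently showed that strongly crepant
categorical resolutions need not be unique.  Theorem~\ref{thm:flop} is an
obstruction of a different kind, since no choice of resolution avoids it.

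\subsection{}
These results fall short of the problem that motivates them.  We do not
prove that birational Calabi-Yau manifolds have isomorphic Hochschild
structures, let alone equivalent derived categories.  The last section
explains why Theorem~\ref{thm:factor} does not give this one wall at a time.

\subsection{}
Section~\ref{sec:prel} collects definitions and the results that we quote.
Section~\ref{sec:factor} constructs the stacks and proves the factorization
theorem.  Section~\ref{sec:hh} contains the bound on Hochschild homology and
the example, and is independent of Section~\ref{sec:factor}.
Section~\ref{sec:rem} discusses what remains.

\vspace{1.5mm}
\noindent
\textbf{Conventions.}  We work over $\C$.  Varieties are irreducible, and
stacks are of finite type with affine diagonal.  Functors between derived
categories are derived.  Cohomology has complex coefficients, and $\dim$
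applied to a graded vector space means total dimension.  We abbreviate
``simple normal crossings'' to snc.

\section{Preliminaries}
\label{sec:prel}

Nothing in this section is new.

\subsection{}
\label{subsec:walls}
The canonical bundle $\omega_\cM$ of a smooth stack $\cM$ is the determinant
of its cotangent complex.  For $\cM=[V/G]$ with $G$ connected reductive, it is
the equivariant line bundle $\omega_V$.

A morphism $\pi:\cM\ra M$ to a variety is a {\em good moduli space} if
$\pi_*$ is exact on quasi-coherent sheaves and $\pi_*\cO_\cM=\cO_M$.  Such a
morphism is unique and $\pi_*$ preserves coherence~\cite{Alp}.  By the
projection formula, $\pi^*$ is injective on Picard groups.

Let $\cL$ be a line bundle on $\cM$.  The semistable locus
$\cM^\pm\subset\cM$ is the union of the non-vanishing loci of all sections of
$\cL^{\pm k}$ over $\pi^{-1}(M^\circ)$, for $k>0$ and $M^\circ\subset M$ affine
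and open.  It has the good moduli space
\[ M^\pm=\Proj_M\bigoplus_{k\geq0}\pi_*\cL^{\pm k}, \]
which is projective over $M$~\cite{Alp}.

\begin{definition}
A {\em crepant wall} is a smooth irreducible stack $\cM$ with a line bundle
$\cL$ and a projective good moduli space $\pi:\cM\ra M$, such that $\pi$ is an
isomorphism over a dense open subset of $M$ and $\omega_\cM$ is the pull-back
of a line bundle on $M$.  Its {\em sides} are $\cM^+$ and $\cM^-$.
\end{definition}

\subsection{}
\label{subsec:wf}
Let $X\dashrightarrow X'$ be a birational map of smooth projective varieties.
Principalization and the weak factorization
theorem~\cite[Theorem~0.3.1]{AKMW},~\cite{Wlo} factor it through smooth
projective varieties $X=X_0,X_1,\dots,X_m=X'$ with the following properties.
\begin{enumerate}
\item For some $i_0$, the maps $X_i\dashrightarrow X$ are morphisms for
$i\leq i_0$ and the maps $X_i\dashrightarrow X'$ are morphisms for $i\geq i_0$.
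The exceptional divisors of these morphisms are snc.
\item For each $i$, one of $X_i$ and $X_{i+1}$ is the blow-up of the other
along a smooth connected center of codimension at least two, which has snc
with the exceptional divisor.
\end{enumerate}

\subsection{}
\label{subsec:adm}
Let $M$ be a smooth projective variety and $\cD\subset\D(M)$ an admissible
subcategory.  The projection onto $\cD$ along $\cD^\perp$ is an integral
transform, with a kernel $\cP\in\D(M\times M)$.  It induces an idempotent on
$HH_*(M)$ with image $HH_*(\cD)$~\cite[Theorem~7.3]{KuzHH}.

The twisted Hochschild-Kostant-Rosenberg isomorphism identifies $HH_*(M)$ with
$H^*(M)$.  By~\cite[Theorem~1.2]{MS} it turns this idempotent into the
correspondence given by the Mukai vector
$v(\cP)=\ch(\cP)\Td_{M\times M}^{1/2}$.  Denoting this operator on $H^*(M)$ by
$e$, we have
\begin{equation}
\label{eq:e}
e^2=e,\qquad \rk e=\dim HH_*(\cD),\qquad e(v(\cG))=v(\cG)\quad
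\text{for }\cG\in\cD.
\end{equation}
The last equality is Grothendieck-Riemann-Roch~\cite[Section~2]{Cal}.  If $\cD$
is equivalent to $\D(X)$ for a smooth projective $X$, the equivalence is an
integral transform by~\cite{Orl}, and so $HH_*(\cD)\cong HH_*(X)$.

\subsection{}
\label{subsec:dec}
Let $f:M\ra Z$ be a morphism of projective varieties with $M$ smooth, and put
$K=f_*\C_M$.  The decomposition theorem~\cite{BBD} gives an isomorphism
\[ K\cong\bigoplus_\alpha L_\alpha\otimes IC_\alpha, \]
where the $IC_\alpha$ are pairwise non-isomorphic simple perverse sheaves and
the $L_\alpha$ are graded vector spaces.  There is also an isomorphism
\[ H_*(M\times_ZM)\cong\bigoplus_k\Hom(K,K[k]). \]
Under it, the action of a correspondence on $H^*(M)=H^*(Z,K)$ is the map
induced on hypercohomology~\cite[Section~8.6]{CG}.

\section{Factorization into crepant walls}
\label{sec:factor}

We first describe a stack that subtracts a given divisor from the canonical
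class.  We then apply the construction to the deformation to the normal
cone.

\subsection{}
Let $\cB$ be a smooth irreducible stack and $D=\sum_ja_jF_j$ a divisor on it,
with integers $a_j\geq0$ and $\sum F_j$ snc.  The line bundles $\cO(F_j)$, with
their canonical sections, define a morphism
\[ h:\cB\ra\cA=\prod_j[\A^1/\Gm]. \]
The snc condition says exactly that $h$ is smooth.  Put $r_j=a_j+1$, and let
$\GL_{r_j}$ act on $\Mat_{r_j}$ by left multiplication.  Taking determinants
gives a morphism
\[ \cQ=\prod_j[\Mat_{r_j}/\GL_{r_j}]\ra\cA. \]
We define $\cB\langle D\rangle=\cB\times_\cA\cQ$, and write
$g:\cB\langle D\rangle\ra\cB$ for the projection.

The morphism $[\Mat_r/\GL_r]\ra[\A^1/\Gm]$ is an isomorphism when $r=1$, and for
every $r$ it is an isomorphism over the open point.  Hence terms with $a_j=0$ or
$F_j=\emptyset$ may be added or removed without changing $\cB\langle D\rangle$.
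The construction commutes with restriction to open substacks.

\begin{proposition}
\label{prop:gadget}
The stack $\cB\langle D\rangle$ is smooth and irreducible, and $g$ is an
isomorphism away from $D$.  The functor $g_*$ is exact on quasi-coherent
sheaves, $g_*\cO=\cO$, and
\[ \omega_{\cB\langle D\rangle}\cong g^*\bigl(\omega_\cB(-D)\bigr). \]
\end{proposition}

\begin{proof}
The projection $h':\cB\langle D\rangle\ra\cQ$ is a base change of $h$, so it is
smooth.  Since $\cQ$ is smooth, so is $\cB\langle D\rangle$.  We have already
seen that $g$ is an isomorphism away from $D$.

The statements about $g_*$ can be checked on smooth charts $\Spec A\ra\cB$ on
which each $F_j$ has an equation $s_j\in A$.  Over such a chart the stack is
\[
\Bigl[\Spec\bigl(A\otimes_{\C[\det u_j]}\C[u_j]\bigr)\Big/\prod_j\SL_{r_j}\Bigr],
\qquad \det u_j\mapsto s_j,
\]
where $\C[u_j]$ is the polynomial ring in the entries of all the matrices.  The
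invariants of $\prod\SL_{r_j}$ in $\C[u_j]$ are the polynomials in the
determinants.  The group is linearly reductive, so taking invariants is exact
and commutes with base change.  Thus $g_*$ is exact and $g_*\cO=\cO$.  In
particular $\cB\langle D\rangle$ is connected, hence irreducible.

Let $\Lambda_j$ be the tautological line bundle on the $j$-th factor of $\cA$,
so that $h^*\Lambda_j=\cO(F_j)$.  We have $\omega_\cA=\bigotimes\Lambda_j^{-1}$.
The determinant of the representation $\Mat_r$ of $\GL_r$ is $\det^r$, so
$\omega_\cQ$ is the pull-back of $\bigotimes\Lambda_j^{-r_j}$.  The relative
canonical bundle of $h'$ is the pull-back of that of $h$.  Therefore
\[
\omega_{\cB\langle D\rangle}\cong h'^*\omega_\cQ\otimes
g^*(\omega_\cB\otimes h^*\omega_\cA^{-1})\cong
g^*\Bigl(\omega_\cB\bigl(\textstyle\sum_j(1-r_j)F_j\bigr)\Bigr).\qedhere
\]
\end{proof}

\subsection{}
Now let $M$ be a smooth projective variety of dimension $n$, and let
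$D=\sum_{j\geq1}a_jE_j$ be an effective divisor on $M$ with snc support.  Let
$C\subset M$ be a smooth connected subvariety of codimension $c\geq2$ which has
snc with $D$.  Write $\beta:\widetilde M\ra M$ for the blow-up of $C$ and $E_0$
for its exceptional divisor, and set
\[ \widetilde D=\beta^*D+(c-1)E_0. \]

\begin{proposition}
\label{prop:wall}
The stacks $M\langle D\rangle$ and $\widetilde M\langle\widetilde D\rangle$ are
the two sides of a crepant wall $\cM$ with good moduli space $M$.  They agree
over $M\setminus C$.  Every point of $C$ has a neighborhood $M^\circ$ with an
\'etale map to $\A^n$ such that
\[ \cM\times_MM^\circ\cong[V/G]\times_{\A^n}M^\circ \]
for a determinantal model $[V/G]$.
\end{proposition}

\begin{proof}
{\em Step 1.}  Let $I$ be the ideal of $C$, with $I^k=\cO_M$ for $k\leq0$.  Put
\[ R=\Spec_M\bigoplus_{k\in\Z}I^kt^{-k},\qquad \cB=[R/\Gm], \]
where $t$ has weight one.  The projection $b:\cB\ra M$ is a good moduli space,
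and it is an isomorphism over $M\setminus C$.

Near a point of $C$ choose \'etale coordinates $z_1,\dots,z_n$ such that
$C=\{z_1=\cdots=z_c=0\}$ and the components of $D$ are coordinate hyperplanes.
Then $R$ has the \'etale coordinates
\[ t,\quad x_1=z_1/t,\ \dots,\ x_c=z_c/t,\quad z_{c+1},\ \dots,\ z_n, \]
of weights $1,-1,\dots,-1,0,\dots,0$.  In particular $\cB$ is smooth.

Let $F_0\subset\cB$ be the divisor $t=0$, and for $j\geq1$ let $F_j$ be the
divisor given by the closure of $E_j\times\Gm$.  These are coordinate
hyperplanes, so their union is snc.  Set $\delta_j=1$ if $C\subset E_j$ and
$\delta_j=0$ otherwise.  Then $b^*E_j=F_j+\delta_jF_0$.  The identity
\[
\frac{dt}{t}\wedge dz_1\wedge\cdots\wedge dz_n=
t^{c-1}\,dt\wedge dx_1\wedge\cdots\wedge dx_c\wedge dz_{c+1}\wedge\cdots\wedge dz_n
\]
of invariant forms shows that $\omega_\cB\cong(b^*\omega_M)((c-1)F_0)$.  Define
\[
D_\cB=b^*D+(c-1)F_0=\sum_{j\geq0}a_jF_j,\qquad
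a_0=c-1+\sum_{j\geq1}\delta_ja_j.
\]
With this choice
\begin{equation}
\label{eq:crepant}
\omega_\cB(-D_\cB)\cong b^*\bigl(\omega_M(-D)\bigr).
\end{equation}

\vspace{2mm}
\noindent
{\em Step 2.}  Consider the line bundle $\cO(F_0)$ on $\cB$.  Sections of its
$k$-th power are the functions of weight $k$ on $R$.  For $k>0$, the functions
of weight $k$ are $\cO_Mt^k$ and those of weight $-k$ are $I^kt^{-k}$.  The two
semistable loci are therefore
\[ \cB^+=\{t\neq0\}=M,\qquad \cB^-=\Proj_M\bigoplus_{k\geq0}I^k=\widetilde M. \]
On $\cB^+$ the divisor $F_0$ is empty and $F_j$ restricts to $E_j$.  On $\cB^-$
the divisor $F_0$ restricts to $E_0$ and $F_j$ restricts to the strict transform
of $E_j$.  So $D_\cB$ restricts to $D$ and to $\widetilde D$, respectively.

\vspace{2mm}
\noindent
{\em Step 3.}  Put $\cM=\cB\langle D_\cB\rangle$, $\pi=b\circ g$ and
$\cL=g^*\cO(F_0)$.  By Proposition~\ref{prop:gadget}, the stack $\cM$ is smooth
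and irreducible, and $\pi$ is a good moduli space which is an isomorphism away
from $C$ and $D$.  The same proposition and~\eqref{eq:crepant} give
\[ \omega_\cM\cong\pi^*\bigl(\omega_M(-D)\bigr). \]
Thus $\cM$ is a crepant wall.  Since $g_*\cL^k=\cO(kF_0)$, all the sections that
define $\cM^\pm$ are pulled back from $\cB$.  Hence $\cM^\pm=g^{-1}(\cB^\pm)$,
and Step~2 gives $\cM^+=M\langle D\rangle$ and
$\cM^-=\widetilde M\langle\widetilde D\rangle$.

\vspace{2mm}
\noindent
{\em Step 4.}  It remains to identify the local model.  Shrink the coordinate
neighborhood $M^\circ$ of Step~1, add components with coefficient zero, and
renumber, so that $E_j=\{z_j=0\}$ for $1\leq j\leq n$.  With $r_j=a_j+1$, the
formula for $a_0$ becomes $r_0=r_1+\cdots+r_c$.

Over $M^\circ$ the stack $\cB$ is the pull-back of $[\A^{n+1}/\Gm]\ra\A^n$, and
the $F_j$ are the pull-backs of the $n+1$ coordinate hyperplanes.  So $\cM$ is
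the pull-back of
\[
[\A^{n+1}/\Gm]\times_{[\A^{n+1}/\Gm^{n+1}]}
\Bigl[V\Big/\prod_{j=0}^n\GL_{r_j}\Bigr].
\]
The determinant map $\prod\GL_{r_j}\ra\Gm^{n+1}$ is surjective.  This fiber
product is therefore the quotient of $V$ by the preimage of the subgroup
\[ \{(\lambda,\lambda^{-1},\dots,\lambda^{-1},1,\dots,1)\}\subset\Gm^{n+1}. \]
That preimage is the group $G$ of~(\ref{subsec:models}).
\end{proof}

\begin{theorem}
\label{thm:factor}
Smooth projective varieties $X$ and $X'$ are $K$-equivalent if and only if
there are smooth stacks $X=\cX_0,\cX_1,\dots,\cX_m=X'$ such that $\cX_i$ and
$\cX_{i+1}$ are the two sides of a crepant wall for each $i$.  The walls can be
chosen so that all good moduli spaces are smooth, and so that each wall is
\'etale locally a determinantal model wherever its sides differ.
\end{theorem}

\begin{proof}
Assume that $X$ and $X'$ are $K$-equivalent, and factor the birational map as
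in~(\ref{subsec:wf}).  The pull-backs of $\omega_X$ and $\omega_{X'}$ to $X_{i_0}$
are isomorphic, because they become isomorphic on a variety dominating both
$X_{i_0}$ and $W$.  So the effective divisors $K_{X_{i_0}/X}$ and
$K_{X_{i_0}/X'}$ are linearly equivalent.  An effective exceptional divisor is
the only member of its linear system, hence they are equal.  We may therefore
define
\[
D_i=K_{X_i/X}\quad(i\leq i_0),\qquad D_i=K_{X_i/X'}\quad(i\geq i_0),
\qquad \cX_i=X_i\langle D_i\rangle.
\]
We have $D_0=0$ and $D_m=0$, so $\cX_0=X$ and $\cX_m=X'$.  Two consecutive
varieties both map to $X$ or both map to $X'$.  Their divisors are thus related
as $D$ and $\widetilde D$ are in Proposition~\ref{prop:wall}, which supplies the
required wall.  The good moduli space of $\cX_i$ is $X_i$.

Conversely, suppose that such a chain is given, and let $X_i$ be the good
moduli space of $\cX_i$.  Let $M$ be the good moduli space of the wall between
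$\cX_i$ and $\cX_{i+1}$.  Then $X_i\ra M\leftarrow X_{i+1}$ are projective and
birational, and both canonical bundles are pulled back from one line bundle on
$M$.  In particular $\omega_{\cX_i}$ descends to a line bundle $N_i$ on $X_i$,
which is unique by~(\ref{subsec:walls}).  On a smooth projective variety that
dominates all the $X_i$ compatibly, the pull-backs of $N_i$ and $N_{i+1}$ are
isomorphic.  Since $N_0=\omega_X$ and $N_m=\omega_{X'}$, the varieties $X$ and
$X'$ are $K$-equivalent.
\end{proof}

When $\omega_X$ is trivial, the proof shows that all the stacks $\cX_i$ and all
the walls have trivial canonical bundle.

\section{Hochschild homology and singular flops}
\label{sec:hh}

We now turn to factorizations through singular varieties.

\subsection{}
The following definition is deliberately broad.

\begin{definition}
\label{def:res}
A {\em linear resolution} of a projective variety $Z$ is an admissible
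subcategory $\cD\subset\D(M)$, where $M$ is a smooth projective variety with a
morphism $f:M\ra Z$, such that
\begin{enumerate}
\item $\cD$ is closed under tensor product with pull-backs of perfect complexes
on $Z$; and
\item some object of $\cD$ has non-zero Chern character in the cohomology of a
general fiber of $f$.
\end{enumerate}
\end{definition}

We do not require $f$ to be birational or $\cD$ to be crepant.  Condition~(2)
holds if $f$ is surjective and $\cO_M\in\cD$, as for the $Z$-linear categorical
resolutions of~\cite{KuzLef,HS}.  It also holds if $f_*\sEnd(\cG)\cong\cO_Z$ for
some $\cG\in\cD$, since the restriction of $\cG$ to a general fiber then has
Euler pairing $1$ with itself.

\begin{theorem}
\label{thm:ih}
If $\cD$ is a linear resolution of $Z$, then
\[ \dim HH_*(\cD)\geq\dim IH^*(Z). \]
\end{theorem}

\begin{proof}
We use the notation of~(\ref{subsec:adm}) and~(\ref{subsec:dec}).

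\vspace{2mm}
\noindent
{\em Step 1.}  We claim that $\cP$ is set-theoretically supported on
$M\times_ZM$.  Let $\Phi$ be the projection onto $\cD$.  Perfect complexes have
duals, so condition~(1) holds for $\cD^\perp$ as well as for $\cD$.  Hence $\Phi$
commutes with tensor product by pull-backs of perfect complexes.

Take a point $x\in M$ and a point $z\neq f(x)$ of $Z$.  Choose a hyperplane
section $H$ of $Z$ that contains $z$ but not $f(x)$.  Then
\[ \Phi(\cO_x)\otimes f^*\cO_H\cong\Phi(\cO_x\otimes f^*\cO_H)=0, \]
so the support of $\Phi(\cO_x)$ does not meet $f^{-1}(z)$.  Since $\Phi(\cO_x)$ is
the restriction of $\cP$ to $\{x\}\times M$, the claim follows.

Consequently $v(\cP)$ vanishes on the complement of $M\times_ZM$, and so comes
from a class in $H_*(M\times_ZM)$.  By~(\ref{subsec:dec}), the operator $e$ is
induced by an element
\[
\tilde e\in\bigoplus_k\Hom(K,K[k])=\bigoplus_{\alpha,\gamma}\ \bigoplus_{j\geq0}
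\Hom(L_\alpha,L_\gamma)\otimes\Ext^j(IC_\alpha,IC_\gamma).
\]
There are no terms with $j<0$ because the $IC_\alpha$ are perverse.  They are
also simple, so the part of $\tilde e$ with $j=0$ has the form
$\sum_\alpha e_\alpha\otimes1$, where $e_\alpha$ is an endomorphism of the
underlying vector space of $L_\alpha$.

\vspace{2mm}
\noindent
{\em Step 2.}  Filter $H^*(M)$ by the subspaces
\[ \bigoplus_\alpha L_\alpha\otimes H^{\geq i}(Z,IC_\alpha). \]
The terms of $\tilde e$ with $j>0$ increase $i$.  So $e$ preserves the filtration,
and acts on the associated graded space by $\sum e_\alpha\otimes1$.  The rank of
a filtered map is at least that of its associated graded map.  By~\eqref{eq:e},
\begin{equation}
\label{eq:rank}
\dim HH_*(\cD)\geq\sum_\alpha\rk(e_\alpha)\cdot\dim H^*(Z,IC_\alpha).
\end{equation}

\vspace{2mm}
\noindent
{\em Step 3.}  Let $IC_0$ be the intersection complex of $Z$ with constant
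coefficients.  It is enough to show that $e_0\neq0$.

Let $z\in Z$ be a general point.  The stalk $(IC_\alpha)_z$ vanishes unless
$IC_\alpha$ has full support, and in that case it lies in the single degree
$-\dim Z$.  The terms of $\tilde e$ with $j>0$ therefore act by zero on
\[ H^*(f^{-1}(z))=\bigoplus_\alpha L_\alpha\otimes(IC_\alpha)_z, \]
and $\tilde e$ acts there by $\sum e_\alpha\otimes1$.  The monodromy invariants in
this space form the summand with $\alpha=0$.

The restriction map $H^*(M)\ra H^*(f^{-1}(z))$ commutes with $\tilde e$ and takes
values in the monodromy invariants.  Let $\cG\in\cD$ be as in condition~(2).  The
restriction of $v(\cG)$ is non-zero, because the square root of the Todd class
is invertible.  It is fixed by $\tilde e$, by~\eqref{eq:e}.  Hence $e_0\neq0$,
and~\eqref{eq:rank} gives the result.
\end{proof}

\subsection{}
We now construct the example.  Let $\Gm^2$ act on $\A^8$, with coordinates and
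weights
\[ x_0,\dots,x_4:\ (1,0),\qquad y_0,y_1:\ (0,1),\qquad u:\ (1,1). \]
There are two GIT chambers, with smooth projective quotients
\begin{align*}
P & =\{x\neq0,\ (y,u)\neq0\}/\Gm^2, && \text{a $\pj^2$-bundle over $\pj^4$,}\\
P^+ & =\{y\neq0,\ (x,u)\neq0\}/\Gm^2, && \text{a $\pj^5$-bundle over $\pj^1$.}
\end{align*}
The sections $x_iy_j$ and $u$ of $\cO(1,1)$ map both quotients to the projective
cone over $\pj^4\times\pj^1$.  These maps contract $\{y=0\}\cong\pj^4$ in $P$ and
$\ell=\{x=0\}\cong\pj^1$ in $P^+$ to the vertex, and they are isomorphisms
elsewhere.  Blowing up either locus gives the blow-up of the cone at its vertex.

The anticanonical class is $(6,3)$.  Choose a general polynomial of this weight,
\[ F=u^3F_0(x)+u^2F_1(x,y)+uF_2(x,y)+F_3(x,y), \]
where $F_j$ has degree $3+j$ in $x$ and degree $j$ in $y$.  Let $X\subset P$ and
$X^+\subset P^+$ be the hypersurfaces $F=0$.

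\begin{theorem}
\label{thm:flop}
The variety $X$ is a smooth Calabi-Yau fivefold, $X^+$ is locally factorial and
terminal, and $X\dashrightarrow X^+$ is a flop.  Every linear resolution $\cD$ of
$X^+$ satisfies
\[ \dim HH_*(\cD)\geq\dim HH_*(X)+8. \]
In particular, $\cD$ is not equivalent to $\D(X)$.
\end{theorem}

\begin{proof}
{\em Step 1.}  The nef cone of $P$ is spanned by $(1,0)$ and $(1,1)$.  So $(6,3)$
is ample, and hence very ample, on the smooth toric variety $P$.  It follows that
$X$ is smooth with trivial canonical bundle, and the Lefschetz theorem gives
$\operatorname{Pic}X=\operatorname{Pic}P=\Z^2$.  The scheme $X\cap\{y=0\}$ is the
smooth cubic threefold $S=\{F_0=0\}\subset\pj^4$.  The curve $\ell$ lies in $X^+$,
and
\[ X\setminus S\cong X^+\setminus\ell. \]

Thus $X^+$ is a hypersurface that is smooth away from a curve, so it is normal.
Its canonical bundle is trivial by adjunction.  It has the same divisor class
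group as $X$, and this group is generated by restrictions of line bundles on
$P^+$.  So $X^+$ is locally factorial.

The maps to the cone give small contractions of $X$ and $X^+$ onto the same normal
variety, each of relative Picard number one.  The bundle $\cO(1,0)$ is ample on
$S$ and has degree $-1$ on $\ell$.  Hence $X\dashrightarrow X^+$ is a flop.

\vspace{2mm}
\noindent
{\em Step 2.}  The strict transforms of $X$ and $X^+$ in the blow-up of the cone
coincide.  Call this variety $W$.  It is the blow-up of $X$ along $S$, so it is
smooth.  The Betti numbers of $S$ are $1,0,1,10,1,0,1$, and $S$ has codimension
two.  Therefore
\begin{equation}
\label{eq:W}
\dim H^*(W)=\dim H^*(X)+14.
\end{equation}

The variety $W$ is also the blow-up $q:W\ra X^+$ of $\ell$.  Along $\ell$ we may
set $u=1$, and then $F$ is $F_0(x)$ plus terms of order at least four in $x$.  So
the exceptional divisor is $S\times\ell$, mapping to $\ell$ by the projection.  Its
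discrepancy is $(5-1)-3=1$, which shows that $X^+$ is terminal.

\vspace{2mm}
\noindent
{\em Step 3.}  The decomposition theorem gives
\[ q_*\C_W[5]\cong IC_{X^+}\oplus\cN, \]
where $\cN$ is supported on $\ell$.  By proper base change, $\cN$ is a direct
summand of $\bigoplus_kH^k(S)\otimes\C_\ell[5-k]$.  The constructible derived
category has the Krull-Schmidt property, so
\[
\cN\cong\bigoplus_k\C_\ell[5-k]^{\oplus n_k},\qquad n_k\leq\dim H^k(S).
\]
Both $q_*\C_W[5]$ and $IC_{X^+}$ are Verdier self-dual, hence so is $\cN$.  The
dual of $\C_\ell[5-k]$ is $\C_\ell[k-3]$, which gives $n_k=n_{8-k}$.  Since
$H^5(S)=H^8(S)=0$, we get $n_3=n_0=0$.  Only $n_2$, $n_4$ and $n_6$ can be
non-zero, and each is at most one.  Thus $\dim H^*(X^+,\cN)\leq6$,
and~\eqref{eq:W} yields
\[ \dim IH^*(X^+)\geq\dim H^*(W)-6=\dim H^*(X)+8. \]

Finally, $\dim HH_*(X)=\dim H^*(X)$ by the Hochschild-Kostant-Rosenberg theorem.
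The inequality now follows from Theorem~\ref{thm:ih}, and the last assertion
follows from~(\ref{subsec:adm}).
\end{proof}

Taking products with abelian varieties, and using the K\"unneth formula, gives
flops with trivial canonical class and a strict inequality in every dimension
$n\geq5$.

\section{The remaining problem}
\label{sec:rem}

\subsection{}
Derived equivalences across a wall are usually built from window
subcategories~\cite{BFK,HL,HLS}.  In view of Theorem~\ref{thm:factor}, one might
look for a subcategory of perfect complexes on each $\cX_i$, linear over $X_i$,
to play the role of $\D(X)$.  Its Serre functor should be tensor product with
$\omega_{\cX_i}[n]$.  By Proposition~\ref{prop:gadget}, its Serre functor relative
to $X_i$ should then be tensor product with $\cO(-D_i)$.  The next proposition
shows that no object of non-zero rank satisfies this duality when $D_i\neq0$.

\begin{proposition}
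\label{prop:nogo}
Let $M$ be a smooth projective variety and $D\neq0$ an effective divisor with snc
support.  Let $\cG$ be a perfect complex of non-zero rank on $M\langle D\rangle$,
and put $\cE=g_*\sEnd(\cG)$.  Then no morphism $\theta:\cE^\vee\ra\cE(-D)$ is an
isomorphism of $\cE$-bimodules at the generic point of $M$.
\end{proposition}

\begin{proof}
The complex $\cE$ is bounded with coherent cohomology, hence perfect.  The trace
of left multiplication defines a morphism $\rho:\cE\ra\cO_M$, that is, a section
of $\cE^\vee$.  Given $\theta$, we obtain a section $\rho(\theta(\rho))$ of
$\cO_M(-D)$.

At the generic point, $\cE=\End(U)$ for a graded vector space $U$ whose Euler
characteristic is $d=\rk\cG\neq0$.  There $\rho$ is $d$ times the supertrace, so it
is a non-zero central element of the bimodule $\cE^\vee$.  If $\theta$ is
generically an isomorphism of bimodules, then $\theta(\rho)$ is generically a
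non-zero scalar $\lambda$.  It follows that $\rho(\theta(\rho))=\lambda d^2\neq0$.
This is impossible, because $H^0(M,\cO_M(-D))=0$.
\end{proof}

\subsection{}
So neither factorization can in general be followed by categories of the kind
considered here, which are local over the intermediate spaces.  For flops this is
Theorem~\ref{thm:flop}, and for the walls of Theorem~\ref{thm:factor} it is
Proposition~\ref{prop:nogo}.  Neither statement rules out an equivalence between
the two smooth ends.  In particular, this paper leaves unanswered the following
question, to which the conjecture of Bondal, Orlov and Kawamata predicts a
positive answer.

\begin{question}
Do birational smooth projective varieties with trivial canonical bundle have
isomorphic Hochschild structures?
\end{question}

\end{document}
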